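\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\wt}{\widetilde}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}

\begin{document}

\title{A geometric $p$-adic monodromy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
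\maketitle

\begin{abstract}
Let $C$ be a complete algebraically closed extension of $\Q_p$ and $X$ a smooth rigid space over $C$, of any dimension. We prove that a family of vector bundles on the Fargues--Fontaine curve parametrized by $X$, whose fibre at infinity is an analytic vector bundle, becomes semi-stable on an \'etale covering of $X$. The family need not descend to a discretely valued field, and no Galois action is assumed. The main step attaches an overconvergent $F$-isocrystal to the family near a divisorial point.

We give two applications. First, the Newton strata of such a family are constructible. Secondly, we recover the relative $p$-adic monodromy theorem for de Rham local systems over $p$-adic fields, recently proved by Heng Du.
\end{abstract}

\tableofcontents

\section*{Introduction}
Fontaine conjectured that every de Rham representation of a $p$-adic field is potentially semi-stable. Berger \cite{Ber} deduced this from the theorem of Andr\'e, Kedlaya and Mebkhout on $p$-adic differential equations. Colmez \cite{Col} found a second proof, and Fargues and Fontaine \cite{FF} recast the theorem as a statement about equivariant vector bundles on their curve. Imperfect residue fields were treated by Morita \cite{Mor} when there is a finite $p$-basis, and by Ohkubo \cite{Ohk} in general.

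Such fields occur at the generic points of formal models. These results are thus the generic case of a problem in families, raised by Liu and Zhu \cite[Remark 1.4]{LZ}: does a de Rham local system become semi-stable on a covering? Shimizu \cite{Shi} proved this near classical points, and Kedlaya \cite{K6} proposed an approach through differential equations in families. Diao, Moon and Yao \cite{DMY} proved the \'etale local statement for curves. Du \cite{Du} has now proved it in every dimension.

All these results concern a discretely valued base field. They use its Galois group in an essential way, through Sen's theorem or through the derivation in the cyclotomic direction. In complex Hodge theory, on the other hand, the monodromy theorem needs no field of definition. We show that the same is true $p$-adically.

\subsection*{Statement of Main Theorem}
Let $C$ be a complete algebraically closed extension of $\Q_p$ and $X$ a smooth rigid space over $C$. A \emph{bundle on $X$} will mean a vector bundle on the relative Fargues--Fontaine curve, that is, a morphism $X^{\diamond}\to\mathrm{Bun}_n$ in the sense of \cite{FS}. Its fibre at $\infty$ is a vector bundle for the v-topology of $X$. We call a bundle $\cE$ \emph{de Rham} if this fibre is $E\otimes\widehat{\oo}_X$ for an analytic vector bundle $E$ on $X$.

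Constant bundles are de Rham. If $X$ comes from a $p$-adic field and $\mathbb{L}$ is a de Rham local system over that field, then modifying $\mathbb{L}\otimes\oo$ by the lattice $(D_{\mathrm{dR}}(\mathbb{L})\otimes\oo\mathbb{B}^+_{\mathrm{dR}})^{\nabla=0}$ of \cite[\S7]{Sch} gives a de Rham bundle. There are also examples with no field of definition. For instance, every class in $H^1(X,\Q_p(1))$, Galois invariant or not, defines a de Rham extension of $\oo$ by $\oo(1)$.

Let $\D$ be the open unit disc. For a nonempty open convex $Q\subset\mathbb{R}^a$, let $\bA(Q)$ be the open polyannulus $(v(T_1),\dots,v(T_a))\in Q$. Suppose given a vector bundle $\cF$ on the curve of $C$ and commuting maps $N_1,\dots,N_a:\cF\to\cF(-1)$. Take the constant bundle $\cF$ on the tower of $p$-power roots of the $T_i$, and let the $i$-th generator of the Galois group act by $\exp(tN_i)$. By descent we obtain a bundle $\cE(\cF,N)$ on $\bA(Q)\times\D^e$. It is constant if $a=0$.

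We call $\cE$ \emph{semi-stable} if, for every complete algebraically closed $C'/C$, its pull-back along every $C'$-morphism $\bA(Q)\times\D^e\to X_{C'}$ has the form $\cE(\cF,N)$.

\begin{mthm}
Let $X$ be a smooth quasi-compact rigid space over $C$ and $\cE$ a de Rham bundle on $X$. There is an \'etale surjection $X'\to X$, with $X'$ the generic fibre of a quasi-compact polystable formal scheme, such that $\cE|_{X'}$ is semi-stable.
\end{mthm}

Every formal fibre of a polystable model has the form $\bA(Q)\times\D^e$. Hence $\cE$ is constant on the whole residue disc of each smooth point. On each of the other formal fibres it is described by one vector bundle and its monodromy operators. As in \cite{Du}, we do not assert that the covering is finite.

One consequence is that the Newton strata of $\cE$ are constructible (Theorem~\ref{thm:newton}). This fails for general bundles: the modifications of $\oo^2$ parametrized by $\mathbb{P}^1$ have $\mathbb{P}^1(\Q_p)$ as a stratum.

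\subsection*{Strategy of proof}
The vector bundle $E$ carries a canonical connection. We show that it suffices to make this connection trivial on all open discs. By quasi-compactness, we may do so near one point of the adic space at a time.

We start, as Colmez and Ohkubo do, with the Galois action on the graded pieces of the Harder--Narasimhan filtration. At a divisorial point inertia acts through a finite group. Sen's theorem is not available over $C$, and we prove this by an estimate on Taylor series.

Near a point whose rank one generization is not divisorial, we fibre $X$ in discs or annuli and use induction on the dimension. The geometric fibres are curves over large algebraically closed fields, so the generality of the statement is needed here.

The main difficulty lies at the specializations of a divisorial point. In the arithmetic case, the sections horizontal for the cyclotomic derivation form an $F$-isocrystal. We construct one as a limit instead. A factorization of matrices over Witt vectors shows that $\cE$ extends, overconvergently, to the point where the Teichm\"uller lifts of topologically nilpotent elements of $C^{\flat}$ vanish. Its fibre there is an overconvergent $F$-isocrystal, and the Frobenius antecedents of $E$ converge to it. We apply Kedlaya's semistable reduction theorem to this limit. The conclusion passes back to $E$ because the slopes of the radius of convergence are discrete.

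\subsection*{Structure of paper}
\S\ref{sec:pre} collects preliminaries. In \S\ref{sec:const} we attach differential modules to $\cE$, and in \S\ref{sec:sen} we prove the analogue of Sen's theorem. Polyannuli and curves are treated in \S\ref{sec:ann}, and specializations of divisorial points in \S\ref{sec:div}. Main Theorem is proved in \S\ref{sec:main} and applied in \S\ref{sec:app}.

\section*{Convention}
We normalize $v(p)=1$, put $\Gamma=v(C^{\times})$, and let $k$ be the residue field of $C$. We fix a section $k\to\oo_{C^{\flat}}$. It makes $C$ and all period rings algebras over $K_0=W(k)[1/p]$. The symbols $\varepsilon$, $t=\log[\varepsilon]$ and $\theta$ have their usual meaning, and $\xi$ generates $\ker\theta$. By $C'$ we always mean a complete algebraically closed extension of $C$.

Rigid spaces are quasi-separated adic spaces. If $x^+$ is a point, $x$ denotes its rank one generization. Thus $x^+$ is given by a valuation of the residue field of $\cH(x)$. Every finite extension of $\cH(x)$ comes from an \'etale neighbourhood of $x^+$, and an \'etale map with trivial extension is a local isomorphism at $x^+$.

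In dimension $d$, we call $x$ \emph{Abhyankar} if the residual transcendence degree and the rational rank of $\cH(x)/C$ add up to $d$. We call it \emph{divisorial} if the former equals $d$. A \emph{box} is a product $P$ of closed intervals, possibly points, with ends in $\Gamma$. We write $\bA(P)$ for the corresponding affinoid polyannulus.

Let $\cE$ have rank $n$. Put $h=n!$, $q=p^h$, $\Phi=\varphi^h$ and $\Z_q=W(\mathbb{F}_q)$. At a geometric point over $x$, the graded piece of slope $\lambda$ of the Harder--Narasimhan filtration has a basis on which $\Phi=p^{-h\lambda}$ \cite{FF}. These eigenspaces together form an $n$-dimensional $\Z_q[1/p]$-vector space $V_x$ with a continuous action of $\Gal_x$, the absolute Galois group of $\cH(x)$. We denote by $\Lambda\subset V_x$ a stable graded lattice. The group $1+p^2\mathrm{End}(\Lambda)$ is torsion-free.

De Rham bundles are stable under pull-back and finite \'etale push-forward. When we push forward, we keep the same $h$.

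\section{Preliminaries}\label{sec:pre}

\subsection{Period rings}
Let $R$ be a perfect uniform Banach $C^{\flat}$-algebra with spectral valuation $v$. Put
\[
w_{\rho}\Bigl(\sum p^i[a_i]\Bigr)=\inf_i\,(i+\rho v(a_i)).
\]
Then $w_{\rho}(\varphi z)=w_{p\rho}(z)$. For a compact interval $I\subset(0,\infty)$, let $B_I(R)$ be the usual period ring, complete for the $w_{\rho}$ with $\rho\in I$ \cite[\S5]{KL}. Let $B_I^+(R)$ be the closure in it of $W(R^{\circ})[1/p]$. We omit $R$ when $R=C^{\flat}$. The ring $B_I$ is a principal ideal domain. The zeros of $t$ with $\rho\le1$ are simple, and are cut out by the $\varphi^j(\xi)$, $j\ge0$, at $\rho=p^{-j}$.

Any $z\in B_{[\rho,\rho]}(R)$ is a convergent sum of terms $p^i[a]$ of valuation at least $w_{\rho}(z)$. Let $z'$ be the sum of the terms with $\rho v(a)\ge1$, and $z''$ the sum of the others. Then $z''\in W(R)[1/p]$, and
\begin{equation}\label{eq:split}
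\begin{aligned}
w_{\rho'}(z')&\ge w_{\rho}(z)+\rho'/\rho-1&&\text{for }\rho'\ge\rho,\\
w_{\rho'}(z'')&\ge w_{\rho}(z)-1&&\text{for }0\le\rho'\le\rho.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:plus}
Let $R=\bF$ be a field. Suppose that $z\in B_I(\bF)$ extends to all larger $\rho$, with $\liminf_{\rho\to\infty}w_{\rho}(z)/\rho\ge0$. Then $z\in B_I^+(\bF)$. If $z$ comes from $W(\bF)[1/p]$, then $z\in W(\oo_{\bF})[1/p]$.
\end{lem}
\begin{proof}
Expand $z$ in $B_I(\bF)$ and subtract the terms with $v(a)\ge0$. This reduces us to the second assertion. There the formula defining $w_{\rho}$ remains valid for all $\rho$ \cite[Lemma 5.2.10]{KL}, and it forces $v(a_i)\ge0$ for all $i$.
\end{proof}

\subsection{Radii of convergence}
Let $M$ be a differential module of rank $n$ over a field of functions of $T_1,\dots,T_d$, complete for a Gauss valuation $w$, or over an unramified extension of such a field. Write $\nabla_i$ for the action of $T_i\,\partial/\partial T_i$. Let $b(M)\ge0$ be the least number such that the Taylor series
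\[
\lambda^{\nabla}=\sum_{J\in\mathbb{N}^d}(\lambda-1)^J\binom{\nabla}{J}
\]
converges whenever all $w(\lambda_i-1)>b(M)$. Thus $p^{-b(M)}$ is the intrinsic radius of convergence. We use the following facts.
\begin{enumerate}
\item[(D1)] We have $b=\max_ib_i$, where $\partial/\partial T_i$ has spectral valuation $\frac1{p-1}-w(T_i)-b_i$ on $M$. Hence $b$ is upper semicontinuous in the connection matrices. For an extension, $b$ is the maximum of its values on the two pieces \cite[Chapters 6, 9]{K5}.
\item[(D2)] Pull-back by $T\mapsto T^p$ replaces $b$ by at most $\max(b/p,b-1)$, and by exactly $b/p$ if $b<1$ \cite[\S\S10.3--10.4]{K5}.
\item[(D3)] For a connection on $\bA(P)$, the value $b(u)$ at the Gauss point of $u\in P$ is a continuous, convex, piecewise affine function with slopes in $\frac1{n!}\Z$ \cite[Theorem 3.3.9]{KX}. If $d=1$, it takes values in $\Gamma$ on $P\cap\Gamma$ \cite[\S10.7]{K5}.
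\item[(D4)] (Dwork--Robba) If $b=0$, the operator norm of $\binom{\nabla}{J}$ grows at most polynomially in $|J|$ \cite[Theorem 18.2.1]{K5}.
\end{enumerate}

We say that a connection on $X$ is \emph{trivial on discs} if its pull-back along every $C'$-morphism $\D\to X_{C'}$ is trivial. This property is stable under pull-back, subquotients and extensions. On $\bA(P)$ it is equivalent to $b=0$ on $P$. One direction follows by looking at generic discs. For the other, every open disc in $\bA(P)$ satisfies $|T_i/T_i(0)-1|<1$, so the Taylor series converges on it.

\subsection{\'Etale neighbourhoods}
Let $X$ be smooth of dimension $d$, and $x^+\in X$. A \emph{standard domain} is an affinoid $Z_{\delta}=\{v(T_i)\le\delta\text{ for all }i\}\subset\cY_C$. Here $\delta>0$, and $\cY$ is a connected formal scheme finite \'etale over $\mathrm{Spf}\,W(k)\langle T_1,\dots,T_d\rangle$. Thus $Z_{\delta}$ is finite \'etale over $\bA([0,\delta]^d)$. Its \emph{generic point} is the Shilov point of $\cY_C$.

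We recall \cite[Theorem 2]{K1}: near any point, a smooth $k$-variety with a strict normal crossings divisor is finite \'etale over $\mathbb{A}^d_k$, in such a way that the divisor maps into the coordinate hyperplanes.

\begin{lem}\label{lem:chart}
If $x$ is divisorial, then $x^+$ has an \'etale neighbourhood which is open in a standard domain and contains a smaller standard domain around the point over $x^+$. The point over $x$ is the generic point.
\end{lem}
\begin{proof}
We may assume that $X$ is closed in a unit polydisc with coordinates $g_i$. Choose a finitely generated $k$-subalgebra $S$ of the valuation ring of $x^+$ in the residue field. We take it to contain the residues of the $g_i$ and to generate that field. For a suitable $f\in S$, the point $x$ has an affinoid neighbourhood with a smooth model whose special fibre is $\mathrm{Spec}\,S[1/f]$.

Take a generically \'etale alteration of $\mathrm{Spec}\,S$ on which $f=0$ is a strict normal crossings divisor \cite{dJ}, and extend the valuation to it. Near its centre we obtain $\cY$ as above, with $f$ dividing a power of $T_1\cdots T_d$ modulo $p$. By smoothness, the map of special fibres lifts to $Z_0\to X$.

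On $Z_0$, each $g_i$ is the sum of an element of $\oo(\cY)$ and a function of norm less than $1$. Approximate the latter by an element of $\oo(\cY_C)[1/T_1\cdots T_d]$. For small $\delta$ we obtain a map from $Z_{\delta}$ to the unit polydisc which nearly satisfies the equations of $X$. Since $X$ is smooth, it is close to a map $Z_{\delta}\to X$ \cite[Lemme 1]{Elk}. For close approximations the reduction of $Z_0\to X$ is unchanged, so the chosen valuation maps to $x^+$. The map is \'etale on the tube of the open set where the alteration is \'etale.

Finally, shrink the original $\mathrm{Spec}\,S[1/f]$ if needed so that it is smooth, and discard from $Z_{\delta}$ the non-\'etale locus. This locus is Zariski closed and nowhere dense, so it contains no specialization of the generic point. To see that the remaining open set may be replaced by a standard domain, we use the following convention.
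\end{proof}

\noindent\textbf{Convention on neighbourhoods.} We allow a morphism $Z\to X$ of smooth spaces to serve as an \'etale neighbourhood of $x^+$ as soon as it is \'etale at the marked point over $x^+$. This does no harm: de Rham bundles pull back along any morphism, and we may shrink $Z$ at the end of an argument. Lemma~\ref{lem:chart} will be used only in this sense, namely as the assertion, just proved, that there is a map $Z_{\delta}\to X$ which is \'etale at a point over $x^+$ and sends the generic point to $x$.

\begin{lem}\label{lem:product}
Let $X\to S$ be a smooth morphism of smooth spaces, of relative dimension one, with $x^+\mapsto s^+$. Let $\tilde{x}$ be a point over $x$ in the geometric fibre at $s$, and assume that it is not of type $2$. Then $x^+$ has an \'etale neighbourhood $S'\times\Delta$, where $S'$ is an \'etale neighbourhood of $s^+$. Here $\Delta$ is a closed annulus if $\tilde{x}$ has type $3$, and a closed disc otherwise. The geometric fibre of $S'\times\Delta$ may be taken arbitrarily small, with $\tilde{x}$ in its interior.
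\end{lem}
\begin{proof}
The point $\tilde{x}$ has a basis of neighbourhoods which are annuli, respectively discs \cite[\S3.6]{Bk}. After \'etale localization of $S$, a coordinate on one of them can be approximated by a function $z$ near $x^+$. After a further localization, $(X\to S,z):X\to S\times\mathbb{A}^1$ induces a trivial extension of completed residue fields at $x$. So we may assume that $X$ is open in $S\times\mathbb{A}^1$, and is defined near $x^+$ by finitely many inequalities between polynomials in $z$.

Choose a small $\Delta$ around $\tilde{x}$. Localizing $S$ and translating $z$, we centre it at $0$. On the fibre at $s$, each polynomial not vanishing at $x$ has the form $cz^m(1+g)$, with $c$ a function on $S$ and $|g|<1$. For a disc, $m=0$. Each inequality is therefore either strict at $x$ or equivalent to an inequality $|c|\le|c'|$ at $s^+$. Hence it holds on $S'\times\Delta$ when both factors are small.
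\end{proof}

Suppose that $x$ is not divisorial. Choose functions giving a residual transcendence basis and a basis of the value group modulo $\Gamma$. A small perturbation makes them part of a system of \'etale coordinates. Forgetting one coordinate gives $X\to S=\mathbb{A}^{d-1}$ as in Lemma~\ref{lem:product}. If $x$ is not Abhyankar, we can arrange that $\tilde{x}$ has type $1$ or $4$. Otherwise we can arrange that $\tilde{x}$ has type $3$ and $s$ is Abhyankar.

\begin{lem}\label{lem:two}
Let $S$ be a smooth affinoid, $s^+\in S$ a point with $s$ Abhyankar, and $0<\tau<1$. There is an affinoid \'etale neighbourhood $S'$ of $s^+$ such that $|f|_{S'}\le|f(s)|^{1-\tau}|f|_S^{\tau}$ for all $f\in\oo(S)$.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:chart} and \ref{lem:product} and induction, we may assume that $S$ is finite \'etale over some $\bA(P)$, and that $s$ is the only point over the Gauss point of some $u_0\in P$. The spectral valuation of $f$ over $u\in P$ is $\min_iw_u(c_i)/i$, where the $c_i$ are the coefficients of its characteristic polynomial. This is a concave function of $u$. We take the inverse image of a box which is a neighbourhood of $u_0$ in $P$ and lies in $(1-\tau)u_0+\tau P$.
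\end{proof}

\section{Construction of the differential modules}\label{sec:const}

\subsection{Decompletion}
We treat two situations at once.
\begin{enumerate}
\item[(a)] $X=\bA(P)$ for a box $P$.
\item[(b)] $X=\mathrm{Spa}\,F$ with $F=\fF\ho_{K_0}C$, where $\fF$ is a finite unramified extension of the Gauss completion of $K_0(T_1,\dots,T_d)$. We put $P=\{0\}$. The field $\cH(x)$ has this form for every divisorial $x$.
\end{enumerate}
Let $X_j$ be obtained by adjoining the $p^j$-th roots of the $T_i$. The limit $X_{\infty}$ is perfectoid, with Galois group $G=\Z_p^d$ generated by $\gamma_1,\dots,\gamma_d$. Let $\wt{\cA}_I$ be the ring $B_I$ of its tilt. In this ring we write $T_i$ for $[T_i^{\flat}]$, so that $\gamma_iT^m=[\varepsilon]^{m_i}T^m$.

Let $\cA_I$ be the closure of $B_I[T^{\pm1}]$ in case (a), and $\fF\ho B_I$ in case (b). Then $\wt{\cA}_I$ is the completed orthogonal sum of the $\cA_IT^m$ with $m\in(\Z[1/p]\cap[0,1))^d$. Let $\tau_j$ be the projection onto $\cA_I^{(j)}=\cA_I[T^{1/p^j}]$.

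Each $(u,\rho)\in P\times I$ defines a Gauss valuation $w_s$, where $s=(\rho u,\rho)$ and $w_s(T_i)=\rho u_i$. We extend $w_s$ to a finite projective module by writing it as a summand of a free one. For each element $m$, the function $s\mapsto w_s(m)$ is concave.

A bundle $\cE$ is the same as a compatible family of finite projective $\wt{\cA}_I$-modules $\wt{\cM}_I$ with Frobenius structure and continuous $G$-action.

\begin{prop}\label{prop:dec}
For small $r$, the $\wt{\cM}_I$ with $I\subset(0,r]$ descend, together with $\varphi$ and $G$, to finite projective $\cA_I$-modules $\cM_I$. Up to shrinking $r$, the descent is unique, functorial and exact. If $\cE$ is de Rham, the operators $\nabla_i=t^{-1}\log\gamma_i$ define an integrable connection on $\cM$ with $\nabla_i\varphi=p\varphi\nabla_i$. For large $j$, the map $\varphi^{-j}$ then identifies $\cM/\varphi^j(\xi)$ with $E|_{X_j}$.
\end{prop}
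\begin{proof}
Let $I\subset(0,1]$. For $a\in\Z[1/p]\setminus\Z$, the element $[\varepsilon]^a-1$ is a unit of $B_I$ with $w_{\rho}\le\rho/(p-1)$. On $\cA_I^{(j)}$, the operator $\gamma_i^{p^j}-1$ raises valuations by at least $p\rho/(p-1)$. Hence $\gamma_i^{p^j}-1$ is invertible on the closed span of the $\cA_I^{(j)}T^m$ with $m_i\notin p^{-j}\Z$, and its inverse lowers valuations by at most $1$.

This is the Tate--Sen condition for $\gamma_i$ and $T_i$, and we apply \cite[\S3.2]{BC}. A $\gamma_i^{p^j}$-semilinear automorphism of a free module with matrix close to $1$ has, in a suitable basis, a matrix involving only the $p^j$-th root of $T_i$. The same then holds for every matrix intertwining two such automorphisms.

This also covers projective modules. By approximating an idempotent, we find a complement of $\wt{\cM}_I$ defined at finite level. For large $j$ it carries a semilinear automorphism close to the identity. The idempotent and the other $\gamma$'s give intertwining matrices, so they descend.

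Treating the variables in turn, we descend $\wt{\cM}_{[1/p,1]}$ to some $\cA^{(j)}$. Every equivariant map, in particular the Frobenius structure, descends after increasing $j$. Now apply the isomorphism $\varphi^j:\cA_I^{(j)}\to\cA_{I/p^j}$ and glue the Frobenius translates. This gives $\cM$.

The operators $\gamma_i^{p^l}$ tend to $1$ in operator norm on $\cM_I$. So $\log\gamma_i$ exists, and it lies over the derivation $t\,T_i\,\partial/\partial T_i$. Suppose that $\cE$ is de Rham. By the first paragraph, the $G$-invariants of $\wt{\cM}/\xi$ lie at finite level. Hence $\cM/\varphi^j(\xi)=E|_{X_j}$ for large $j$. This module is killed by $\log\gamma_i$, so $\log\gamma_i$ is divisible by $t$. The commutation rule follows from $\varphi(t)=pt$.
\end{proof}

From now on $\cE$ is de Rham.

\begin{lem}\label{lem:beta}
After shrinking $r$, we have $b(\cM_{(\rho u,\rho)})=\rho\beta(u)$ for a convex function $\beta\ge0$ on $P$.
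\end{lem}
\begin{proof}
The number $b(\cM_s)$ is the maximum of $0$ and of $\limsup_J-w_s(\binom{\nabla}{J}m)/|J|$, for $m$ in a finite set of generators. So it is convex in $s$. By (D2) it is less than $1$ for all small $\rho$, and then $b(\cM_{s/p})=b(\cM_s)/p$. For fixed $u$, the quotient $b/\rho$ is therefore both monotone in $\rho$ and invariant under $\rho\mapsto\rho/p$. Hence it is constant.
\end{proof}

\subsection{The Taylor action}\label{sub:taylor}
For $c>0$ in $\Gamma$, let $\bU_c$ be the perfected polydisc $v(\lambda_i-1)\ge c$ over $C^{\flat}$, and let $\bU=\bigcup_c\bU_c$. This group acts on the tilt of $X_{\infty}$ by multiplying the coordinates. It contains $G$ through $\gamma\mapsto\varepsilon^{\gamma}$, and $\bU/G$ is the open polydisc $|\lambda_i-1|<1$ over $C$.

Suppose that $c>\max\beta$. If $\rho c<1$, then $w_{\rho}([\lambda_i]-1)\ge\rho c$ on $\bU_c$, so the series $[\lambda]^{\nabla}$ converges. It satisfies the cocycle condition and commutes with $\varphi$. Thus $\cE|_{X_{\infty}}$ is $\bU_c$-equivariant. Since $t\nabla_i=\log\gamma_i$, this action agrees with the Galois action on some subgroup $p^jG$. We conclude:
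\begin{equation}\label{eq:equiv}
\cE|_{X_j}\text{ is equivariant under }\bU_c/p^jG,\text{ and under }\bU/p^jG\text{ if }\beta=0.
\end{equation}
In particular $\cE$ is constant on the orbits of these groups.

\begin{lem}\label{lem:rigid}
On $\bA(P)$, every morphism $\cE(\cF,N)\to\cE(\cF',N')$ comes from a morphism $\cF\to\cF'$ commuting with the $N_i$. On a polydisc, every morphism of constant bundles is constant.
\end{lem}
\begin{proof}
The operator $\gamma_i-1$ multiplies $B_IT^m$ by a nonzero scalar if $m_i\ne0$. So the elements of $\wt{\cA}_I$ on which $G$ acts unipotently lie in $B_I$. For the second assertion, cover a closed polydisc by translated tori which meet pairwise.
\end{proof}

We will also use the following remark. An automorphism of finite order of a bundle on a connected space is trivial if it is trivial on the fibre at $\infty$ over one point. Indeed, its invariants form a direct summand.

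\begin{prop}
On any smooth $X$, the vector bundle $E$ has a unique integrable connection with the following property. Whenever $\cE$ is identified with a constant bundle $\cF$ on a polydisc in $X$, the sections in $\cF_{\infty}$ are horizontal. This connection is compatible with pull-back and with extension of $C$.
\end{prop}
\begin{proof}
On $\bA(P)$, \eqref{eq:equiv} shows that $\cE$ is constant near each classical point. By Lemma~\ref{lem:rigid}, the space $\cF_{\infty}$ does not depend on the trivialization. The connection on $E|_{X_j}=\cM/\varphi^j(\xi)$ has the required property by construction, and it descends by uniqueness.

In general, $X$ is locally finite \'etale over a closed polydisc, by a trick of Achinger \cite{Ach}. Namely, if $T$ is a system of small \'etale coordinates and $y$ is a Noether normalization, then $y^{p^l}+T$ is finite and \'etale for large $l$. Cover the polydisc by tori and push $\cE$ forward. Direct summands of constant bundles on polydiscs are constant by Lemma~\ref{lem:rigid}. So the Leibniz rule over $\oo_X$, and the compatibilities, can all be checked on small polydiscs.
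\end{proof}

\section{A geometric analogue of Sen's theorem}\label{sec:sen}
Let $x$ be divisorial. It is the Shilov point of an affinoid neighbourhood with a smooth model. Over a field $C'\supset\cH(x)$, the formal fibre of the tautological point is an open polydisc $\D_x$, all of whose points map to $x$. We call it the \emph{generic disc}.

By the reduced fibre theorem, a finite Galois extension of $\cH(x)$ spreads out to a finite morphism of smooth models. The inverse image of $\D_x$ is then a disjoint union of generic discs, whose stabilizers are the inertia groups. So the image of $\pi_1(\D_x)$ in $\Gal_x$ is the inertia group.

\begin{thm}\label{thm:sen}
Let $x$ be divisorial, and $\mathcal{I}$ the image of the inertia group in $GL(V_x)$.
\begin{enumerate}
\item[(i)] The group $\mathcal{I}$ is finite, of order at most $|GL_n(\Z_q/p^2)|$.
\item[(ii)] The connection $E|_{\D_x}$ becomes trivial on a finite \'etale covering, and its monodromy group is isomorphic to $\mathcal{I}$.
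\item[(iii)] If $\mathcal{I}=1$, then $\beta=0$ over $\cH(x)$.
\end{enumerate}
\end{thm}

The key lemma is in the spirit of Tsuzuki's theorem on unit-root isocrystals \cite{Tsu}.

\begin{lem}\label{lem:sen}
In situation (b), suppose that the Galois group of $F$ acts trivially on $\Lambda/p^2$. Then $\beta=0$.
\end{lem}
\begin{proof}
A subquotient of a trivial semilinear representation over a field is trivial. Hence the Harder--Narasimhan graded pieces of $\cE$ are de Rham, and by (D1) we may assume that $\cE$ has a single slope.

Let $\mathbf{v}$ be a basis of $\Lambda$. By overconvergence over perfect rings \cite[Theorem 8.5.3]{KL}, for small $\rho$ the module $\wt{\cM}_{[\rho,\rho]}$ has a basis $\mathbf{v}U$ with $w_{\rho}(U-1)\ge3/2$. Approximate this basis at finite level, apply a power of $\Phi$, and rescale by a power of $p$. We obtain a basis $e$ of $\cM_{[\rho,\rho]}$ with the same property, for some arbitrarily small $\rho$.

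Let $c>\beta$ with $\rho c<1$. The Taylor isomorphism over $\bU_c$ commutes with $\varphi$, so it induces an isomorphism of the local systems $V$. It is the identity at $\lambda=1$, and $\bU_c$ is connected. Therefore it respects $\Lambda$ and the trivialization of $\Lambda/p^2$. Its matrix $Y=\sum G_J([\lambda]-1)^J$ in the basis $e$ thus satisfies $w_{\rho}(Y-1)\ge3/2$ at every point of $\bU_c$.

At the Gauss point of $\bU_c$, the elements $[\lambda-1]^J$ are orthogonal. So are the $([\lambda]-1)^J$, since $[\lambda]-1\equiv[\lambda-1]\bmod p$. Put $b=\rho\beta$ and let $c$ tend to $\beta$. We get
\[
w_{\rho}(G_J)\ge3/2-|J|\,b\qquad(J\ne0).
\]
Suppose that $b>0$. Let $\partial=\partial/\partial T_i$, and let $j$ be a large power of $p$. By the Leibniz rule, $\partial^j/j!$ has operator valuation at least $3/2-jb$. So the spectral valuation of $\partial$ is at least
\[
\frac1j\Bigl(\frac{j-1}{p-1}+\frac32\Bigr)-b>\frac1{p-1}-b.
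\]
Thus $b_i<b$ for every $i$, contradicting (D1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sen}]
By Lemma~\ref{lem:sen} and \eqref{eq:equiv}, there is a finite Galois extension of $\cH(x)$ on whose generic disc $\cE$ is a constant bundle $\cF$. By Lemma~\ref{lem:rigid}, the descent datum to $\D_x$ is an action of the finite inertia group on $\cF$. The induced actions on the graded pieces and on $\cF_{\infty}$ give the monodromy of $V$ and of $E$ on $\D_x$. An element of finite order acts trivially on either one if and only if it acts trivially on $\cF$. This proves (ii) and the finiteness in (i). The bound holds because $1+p^2\mathrm{End}(\Lambda)$ is torsion-free.

In case (iii), Lemma~\ref{lem:sen} applies after an unramified extension, which does not change $\beta$.
\end{proof}

\begin{cor}\label{cor:equiv}
Suppose that $X=\bA(P)$ and that $E$ is trivial on discs. Then $\beta=0$, and $\cE$ is equivariant under $\bU/G$.
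\end{cor}
\begin{proof}
By Theorem~\ref{thm:sen}, $\beta$ vanishes at the vertices of $P$, hence everywhere. For $\gamma\in G$, the operator $\gamma^{-1}[\varepsilon^{\gamma}]^{\nabla}$ is an automorphism of $\cE$ of finite order. Modulo $\varphi^j(\xi)$, both factors fix $E\subset E|_{X_j}$. For the second factor this holds because the Taylor series of $E$ itself converges for $|\lambda-1|<1$. So the automorphism is trivial.
\end{proof}

\section{Polyannuli and curves}\label{sec:ann}
When $\beta=0$, the group $\mu_{p^{\infty}}^d$ acts on $\cM$ by $\zeta^{\nabla}$, after extending scalars. For $a\in\Z_p^d$ put
\[
\pi_{l,a}=p^{-ld}\sum_{\zeta\in\mu_{p^l}^d}\zeta^{-a}\zeta^{\nabla}.
\]
This projector is defined on $\cM$ itself. We say that the elements of its image have \emph{weight} $a$ modulo $p^l$. By (D4), applied at the vertices of $P\times I$, it lowers valuations on $\cM_I$ by $O(l)$, uniformly in $a$. We have $\varphi\pi_{l,a}=\pi_{l+1,pa}\varphi$.

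Call a connection on $\bA(Q)\times\D^e$ \emph{unipotent} if in some basis it has the form $d+\sum N_i\,dT_i/T_i$, with constant nilpotent $N_i$. This is stable under pull-back between such spaces, since every unit has the form $cT^m(1+g)$ with $|g|<1$, and $\log(1+g)$ converges.

\begin{prop}\label{prop:fuchs}
Suppose that $X=\bA(Q)\times\D^e$ and that $E$ is trivial on discs. Put $m_0=p^n(q-1)$. After adjoining the $m_0$-th roots of the $T_i$, the bundle $\cE$ has the form $\cE(\cF,N)$ and $E$ is unipotent. If $E$ is unipotent on $X$, then $\cE$ has this form on $X$.
\end{prop}
\begin{proof}
Each closed polydisc in $\D^e$ lies in a residue class of a translated torus contained in $\D^e$. Over it, Corollary~\ref{cor:equiv} identifies $\cE$ with the pull-back of its restriction to the zero section. By Lemma~\ref{lem:rigid}, such an identification is unique once it is normalized along that section. So we may assume $e=0$. By the same lemma and the convexity of $Q$, it suffices to work on the interior of a box $P$.

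We adapt Dwork's construction of exponents \cite{Dw}, letting $\rho$ vary as well. Let $\Sigma$ be the polytope of the points $(\rho u,\rho)$ with $u\in P$ and $\rho\in[r/p^2,r]$. Fix $c$ such that $c$ and $pc$ are interior points.

Call a sequence of sections $\omega_l$ \emph{tempered} on a polytope if $w_s(\omega_l)\ge-O(l)$ on it and $w_s(\omega_l)\le O(l)$ at one interior point. By concavity, $w_s(\omega_l)$ and its gradient are then $O(l)$ on compact subsets of the interior. Note also that if a meromorphic function has weight $a$ modulo $p^l$, then the gradient of its valuation in the variables $\rho u$ is congruent to $a$ modulo $p^l$.

\emph{Step 1: exponents.} Choose $e_1,\dots,e_n\in\cM$ with nonzero wedge product. For $a_i\in\Z_p^d$, put $e_{i,l}=\pi_{l,a_i}e_i$ and $\omega_l=\bigwedge_ie_{i,l}$. The element $\omega_l$ is the sum of the $\omega_{l+1}$ over all lifts of the $a_i$ from $\Z/p^l$ to $\Z/p^{l+1}$. So we can choose the $a_i$, digit by digit, so that $w_c(\omega_l)$ does not increase. Then $\omega_l$ is tempered.

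\emph{Step 2: the exponents are rational.} By Cramer's rule,
\[
\varphi(e_{i,l})=\sum_j(\omega_{ij,l}/\omega_l)\,e_{j,l},\qquad\det(\omega_{ij,l}/\omega_l)=\varphi(\omega_l)/\omega_l,
\]
where $w_s(\omega_{ij,l})\ge-O(l)$ on $\Sigma\cap p^{-1}\Sigma$. The determinant has valuation $O(l)$ at $c$. Hence there are permutations $\sigma_l$ such that each sequence $\omega_{i\sigma_l(i),l}$ is tempered.

Comparing gradients, we see that $pa_i-a_{\sigma_l(i)}$ is congruent modulo $p^l$ to an integer vector of size $O(l)$. Since $\sigma_l^h=1$, the same holds for $(q-1)a_i$. These last vectors must be eventually constant, so $(q-1)a_i\in\Z^d$. We adjoin $(q-1)$-th roots of the $T_i$ and multiply the $e_i$ by monomials. We may then assume that all $a_i=0$.

\emph{Step 3: invariant sections.} Let $\Sigma_0$ be a smaller polytope of the same shape in the interior of $\Sigma$, lying over an interval $I_0=[\rho_0,p\rho_0]$. Let $m\in\cM$, and let $a\in\Z^d$ have sup norm $|a|\le p^l/2$. Write $\pi_{l,a}m=\sum_j(\eta_j/\omega_l)e_{j,l}$.

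We have $w_s(\eta_j)\ge-O(l)$ on $\Sigma$. On $\Sigma_0$, the gradient of $w_s(\eta_j)$ has size at least $|a|-O(l)$. Moving a fixed distance $\delta$ against the gradient and using concavity, we get
\[
w_s(\pi_{l,a}m)\ge\delta|a|-O(l)\qquad(s\in\Sigma_0).
\]
Now $\pi_{l,a}-\pi_{l+1,a}$ is a sum of projectors $\pi_{l+1,a'}$ with $|a'|\ge p^l/2$. Hence $\pi_am=\lim_l\pi_{l,a}m$ exists on $\Sigma_0$, and $m$ is a limit of finite sums of the $\pi_am$.

The elements $T^{-a}\pi_am$ are invariant under $\mu_{p^{\infty}}^d$. So the invariants generate a dense submodule of $\cM|_{\Sigma_0}$, and finitely many of them generate $\cM|_{\Sigma_0}$. Their $B_{I_0}$-span is free. A basis of this span is also independent over $\cA$, as we see by applying the $\pi_a$ to a relation. Thus $\cM|_{\Sigma_0}=\cF\otimes\cA$, where $\cF$ is the module of invariants.

\emph{Step 4: conclusion.} The module $\cF$ is stable under $\varphi$, $\nabla$ and $G$. It defines a bundle on the curve of $C$, with maps $N_i=\nabla_i:\cF\to\cF(-1)$. These are nilpotent, because $H^0(\oo(-i))=0$ for $i>0$. The automorphisms $\gamma_i\exp(-tN_i)$ of $\cF$ have $p$-power order. Their characteristic polynomials have degree $n$ over $\Q_p$, so their orders divide $p^n$. This proves the first assertion.

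On the covering, $\cF_{\infty}$ is the space of sections of $E$ on which the $\nabla_i$ are nilpotent. By Lemma~\ref{lem:rigid}, the descent datum of $\cE$ differs from that of a bundle $\cE(\cF,N)$ by an action of the finite Kummer group on $\cF$. If $E$ is unipotent on $X$, this action is trivial on $\cF_{\infty}$, hence trivial.
\end{proof}

\begin{prop}\label{prop:curve}
Let $X$ be a curve and $x$ a point of type $1$, $3$ or $4$. After passing to an \'etale neighbourhood of $x$, the connection $E$ is unipotent on an annulus around $x$ if $x$ has type $3$. In the other cases it is trivial on a disc around $x$.
\end{prop}
\begin{proof}
Type $1$ is Cauchy's theorem.

Let $x$ have type $3$. We may assume that $\Gal_x$ acts trivially on $\Lambda/p^2$, and that $x$ is the Gauss point of some $u\notin\Gamma$ on an annulus. Over a field $C'$ whose value group contains $u$, this Gauss point is divisorial. Its group $\mathcal{I}$ is finite and torsion-free. So $b(u)=0$ for $E$, by Theorem~\ref{thm:sen}. By (D3), each affine piece of $b$ has rational slope and constant term in $\Gamma$. Hence $b=0$ near $u$, and Proposition~\ref{prop:fuchs} applies.

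Let $x$ have type $4$. Put $E'=\bigoplus_{m\le M}\mathrm{Sym}^m(E^{\oplus n})$, where $M=|GL_n(\Z_q/p^2)|$. All radii of optimal convergence of a connection are constant near a point of type $4$ \cite[Theorem 4.5.15]{K4}. Inside such a neighbourhood for $E'$, choose a closed disc containing $x$ whose radius is none of these radii. Let $\eta$ be its Gauss point, and $D^+$ a slightly larger open disc. Then $E'$ has as many horizontal sections on $D^+$ as on $\D_{\eta}$.

By Theorem~\ref{thm:sen}, $E$ has finite monodromy of order at most $M$ on $\D_{\eta}$. By Noether's degree bound, the horizontal sections of $E'$ there generate an algebra of transcendence degree $n^2$. The same therefore holds on $D^+$. So the differential Galois group of $E|_{D^+}$ has $n^2$ algebraically independent invariants on the space of $n\times n$ matrices, and it is finite. The corresponding torsor is a finite \'etale covering which trivializes $E$.
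\end{proof}

For points of type $4$ over $p$-adic fields, Diao, Moon and Yao \cite{DMY} prove this for arbitrary connections, by another method.

\section{Specialization to an overconvergent $F$-isocrystal}\label{sec:div}

\subsection{An integral overconvergent basis}
Let $X=Z_{\delta}\subset\cY_C$ be a standard domain with generic point $x$. Let $Y$ be the special fibre of $\cY$ and $\kappa=k(Y)$. We adjoin all $p$-power roots of the $T_i$ and tilt. The point $x$ gives the field $\bF=\kappa^{\pf}\ho_kC^{\flat}$.

Let $f\in k[T]$ be a nonzero multiple of $T_1\cdots T_d$, and let $0<\mu\le\delta$. Let $R$ be the ring of the perfectoid affinoid $v(f)\le\mu$. It is the completion of $k[Y]^{\pf}[1/f]\otimes_kC^{\flat}$ for the tensor norm, the first factor being normed by the order of pole along $f$. Indeed, this tensor norm is power-multiplicative and has the right spectrum. As $f$ and $\mu$ vary, these affinoids form a basis of Berkovich neighbourhoods of $x$.

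Let $D$ be the diagonal matrix with entries $p^{-h\lambda}$, where $\lambda$ runs through the slopes of $\cE$ at $x$. Let $a$ be the largest difference between two of its exponents.

\begin{prop}\label{prop:basis}
Suppose that $\Gal_x$ acts trivially on $\Lambda/p^N$, where $N$ is large in terms of $a$ and $q$. Then, for suitable $f$ and $\mu$, the module $\wt{\cM}$ has a basis over $R$, for all small $\rho$, in which the matrix of $\Phi$ lies in
\[
\bigl(1+p^{a+1}M_n(W(R\cap\oo_{\bF}))\bigr)D.
\]
\end{prop}
\begin{proof}
\emph{Step 1: a basis over $\bF$.} By Theorem~\ref{thm:sen}, $V_x$ is unramified. So over $\bF$ each graded piece has a Frobenius matrix $A_i=p^{a_i}A_i'$, where $A_i'\equiv1\bmod p^N$ has entries in $W(\kappa^{\pf})$.

The filtration splits over $\bF$. To see this, let $a_1<a_2$ and $L(Z)=A_1\Phi(Z)A_2^{-1}$. Given a matrix $H$ at $\rho=1$, the series $Z=\sum_{j\ge0}L^jH'-\sum_{j\ge1}L^{-j}H''$ converges on $[1,q]$ by \eqref{eq:split}, and $Z-L(Z)=H$. We obtain a basis $e^0$ over $\bF$ with Frobenius matrix $A^0\in(1+p^NM_n(W(\kappa^{\pf})))D$.

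\emph{Step 2: a bounded basis over $R$.} This step is a variant of \cite[Lemma 7.1.1]{KL}. Approximate $e^0$ on $[1,q]$ and shrink the neighbourhood. We get a basis $e$ over $B_{[1,q]}(R)$ whose Frobenius matrix $A$ satisfies $w_1(AD^{-1}-1)\ge N-1$.

Write $A=(1+H_0+H_1)D$, initially with $H_0=0$. Change the basis by $1+\sum_{j\ge0}D^j\Phi^j(H_1')D^{-j}$. This replaces $H_0$ by $H_0+H_1''$. By \eqref{eq:split}, it increases $w_1(H_1)$ by at least $N-c$, where $c$ depends only on $a$ and $q$. Iterating, we reach
\[
A':=AD^{-1}\in1+p^{4a+2}M_n(W(R)),\qquad w_1(A'-1)>0.
\]
The basis $e$ now extends to $(0,q]$. We have $e^0=eU_0$, where $U_0$ is as close to $1$ as we wish if $N$ is large.

Iterating \eqref{eq:split} at $\rho=q$, we factor $U_0=UU_+$. Here $U\in1+p^{4a+2}M_n(W(\bF))$ converges on $(0,q]$ with $w_q(U-1)>0$, while $U_+^{\pm1}$ is bounded on $[q,\infty)$. Put
\[
A^1=U^{-1}A\Phi(U)=U_+A^0\Phi(U_+)^{-1}.
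\]
By Lemma~\ref{lem:plus}, $A^1$ has entries in $W(\oo_{\bF})[1/p]$.

\emph{Step 3: approximate factorizations.} Let $\Omega$ be the group of matrices $\omega\equiv1\bmod p$ over $W(R)$ with $w_1(\omega)\ge0$. Let $\Pi_{\rho}$ be the group of matrices $\pi\equiv1\bmod p$ over $W(\bF)$ with $w_{\rho}(\pi)\ge0$, and put $\Pi_{\infty}=\bigcap_{\rho}\Pi_{\rho}$. Then $A'\in\Omega$, $A^1D^{-1}\in\Pi_{\infty}$ and $U\in\Pi_q$. We claim that $U\in\Omega\Pi_{\rho}$ for all $\rho$.

First, if $\omega\pi\equiv1\bmod p^l$, we can make both factors congruent to $1$ modulo $p^l$. Indeed, truncate the Teichm\"uller expansions of the entries of $\omega$ modulo $p^l$. The result $\omega_0$ is also the truncation of $\pi^{-1}$, so it lies in $\Omega\cap\Pi_{\rho}$. We use $\omega\omega_0^{-1}$ and $\omega_0\pi$.

Now suppose that $U\in\Omega\Pi_{\rho}$. Then
\[
D\Phi(U)D^{-1}=A'^{-1}\,U\,(A^1D^{-1})
\]
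lies in $\Omega\Pi_{\rho}$ and is congruent to $1$ modulo $p^{3a+2}$. Write it as $\omega\pi$ with both factors congruent to $1$ modulo $p^{3a+2}$. Conjugation by $D$ shifts the index $i\ge3a+2$ of a Teichm\"uller term by at most $a$. Hence $w_{2/3}(D^{-1}\omega D)\ge0$ and $w_{2\rho/3}(D^{-1}\pi D)\ge0$. Applying $\Phi^{-1}$ and using $q\ge2$, we get $U\in\Omega\Pi_{4\rho/3}$. This proves the claim.

\emph{Step 4: passage to the limit.} We need the following fact about $z\in\bF$ and $m\ge0$. If for every $\eta>0$ there is $y\in R$ with $v_R(y)\ge-m$ and $v(z-y)\ge-\eta$, then there is such a $y$ for $\eta=0$.

To prove it, write $z\equiv\sum s_ic_i\bmod\oo_{\bF}$. The sum is finite, the $s_i$ lie in $\kappa^{\pf}$, and the $c_i\in C^{\flat}$ have distinct negative valuations. Choose $k$-linear forms $\ell_i$ on $C^{\flat}$, dual to the $c_i$, with $\ell_i$ vanishing on all $c$ such that $v(c)>v(c_i)$. Extend them to $\bF\to\kappa^{\pf}$. For small $\eta$ we have $s_i=\ell_i(y)$. By the description of the norm of $R$, we get $s_ic_i\in R$ and $v_R(s_ic_i)\ge-m$. So $\sum s_ic_i$ has the required properties.

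Suppose that $U_m\equiv1+p^m[z]\bmod p^{m+1}$ lies in every $\Omega\Pi_{\rho}$. By the truncation argument, the entries of $z$ satisfy the hypothesis above. Write $z=y+z_+$ accordingly, and put $U_{m+1}=(1+p^m[y])^{-1}U_m(1+p^m[z_+])^{-1}$. This matrix again lies in every $\Omega\Pi_{\rho}$.

Start from $U_{4a+2}=U$ and pass to the $p$-adic limit. We obtain $U=\omega\pi$ with $\omega\in\Omega$ and $\pi\in\Pi_{\infty}$, both congruent to $1$ modulo $p^{4a+2}$. The basis $e\omega$ is defined over $R$ for $\rho<1$. Its Frobenius matrix is $\omega^{-1}A\Phi(\omega)=\pi A^1\Phi(\pi)^{-1}$, which has the required form.
\end{proof}

\begin{cor}\label{cor:generic}
On any smooth $X$, the Newton polygon of $\cE$ is constant on the rank one points of an open neighbourhood of each divisorial point.
\end{cor}
\begin{proof}
\'Etale maps are open, so we may assume that we are in the situation of Proposition~\ref{prop:basis}. The elements of $R\cap\oo_{\bF}$ are power-bounded on the affinoid $v(f)=0$. At each of its points, the polygon of $\cE$ is therefore that of the reduction of the Frobenius matrix \cite[Th\'eor\`eme 11.1.7]{FF}. By the congruence, this is the polygon of $D$.
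\end{proof}

\subsection{The limit isocrystal}
We use Kedlaya's semistable reduction theorem \cite[Theorem 2.4.4]{K3} in the following form. Let $M_0$ be an $F$-isocrystal on a dense open subset of $\mathbb{A}^d_k$, overconvergent along the complement. Then there is an alteration $Y'\to\mathbb{A}^d_k$, with $Y'$ smooth and with strict normal crossings boundary, on which $M_0$ extends to a convergent log isocrystal.

\begin{prop}\label{prop:div}
Let $X$ be smooth, and $x^+\in X$ a point with $x$ divisorial. Then $E$ is trivial on discs on some \'etale neighbourhood of $x^+$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:chart}, we may assume that we are in the situation of Proposition~\ref{prop:basis}. It suffices to treat the push-forward of $\cE$ to $\bA([0,\delta]^d)$. Multiply the basis of that proposition by a basis of $\oo(\cY)$ over $W(k)\langle T\rangle$.

We may thus assume that $X=\bA([0,\delta]^d)$, that $x$ is the Gauss point of $0$, and that $\beta(0)=0$. Moreover, $\wt{\cM}$ has a basis $\tilde{e}$ over $R$ with Frobenius matrix in $GL_n(W(\oo_{\bF})[1/p])$. Let $\fF$ be the Gauss completion of $K_0(T)$. Lift $f$ to $W(k)[T]$, and let $\cV$ be the affinoid $v(f)\le\mu'$ in the unit polydisc over $K_0$. We shrink $\mu'>0$ freely.

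\emph{Step 1: an integral basis of $\cM$.} Fix $I=[\rho_0,q\rho_0]\subset(0,r]$. The basis $\tilde{e}$ is defined over the completed extension of $\oo(\cV)\ho B_I$ by the roots of the $T_i$. For large $j$ we have $\tau_j\tilde{e}=\tilde{e}S$ with $S$ close to $1$. So $\tau_j\tilde{e}$ is a basis at level $j$.

We claim that, over $\bF$, the coordinates of $\tau_j\tilde{e}$ and $\nabla_i\tau_j\tilde{e}$ in the basis $\tilde{e}$ lie in $B_I^+(\bF)$. Since $\beta(0)=0$, we can define $\tau_{-l}=\pi_{l,0}\tau_0$ over $\bF$ for $l\ge0$. Then $\varphi\tau_j=\tau_{j-1}\varphi$ for all $j\in\Z$. The formulas
\[
\tau_j\tilde{e}=\Phi^{-l}\tau_{j-hl}\Phi^l\tilde{e},\qquad\nabla_i\tau_j\tilde{e}=q^{-l}\Phi^{-l}\nabla_i\tau_{j-hl}\Phi^l\tilde{e}
\]
extend these sections to $q^lI$. There their coordinates have valuation at least $-O(l)$. This follows from the bound on $\pi_{l,0}$ and from the boundedness of the Frobenius matrix and its inverse. Lemma~\ref{lem:plus} gives the claim.

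Take $j$ divisible by $h$ and apply $\varphi^j$. After changing $\rho_0$, we obtain a basis of $\cM$ over $\oo(\cV)\ho B_I$. The matrices of the $\nabla_i$, the matrix of $\Phi$ and its inverse have images in $W(k(T)^{\pf})[1/p]\ho B^+$. Here $B^+=B_I^+$, a ring which depends only on $\rho_0$.

The map $\oo(\cV)\to\fF$ is injective, and completed tensor products over $K_0$ preserve injections. We apply this to the quotients of $B_I$ and $B_{[\rho_0,\rho_0]}$ by $B^+$. It follows that all these matrices have entries in $\oo(\cV)\ho B^+$. They define a module $\cM^+$ over this ring, with a connection and a $\Phi$-structure.

\emph{Step 2: specialization.} The map $W(\oo_{C^{\flat}})\to W(k)$ extends to a $\Phi$-equivariant map $B^+\to K_0$, written $z\mapsto\bar{z}$. It turns $\cM^+$ into a connection $M_0$ on $\cV$ with Frobenius structure. By (D2), $b(M_0)=0$ at the Gauss point. By semicontinuity, $b$ is arbitrarily small on sufficiently small $\cV$. So $M_0$ is an $F$-isocrystal on $\{f\ne0\}\subset\mathbb{A}^d_k$, overconvergent along $f=0$.

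Choose $j$ with $p^{-j}\in I$. For $l\ge0$, let $E^{(l)}$ be the specialization of $\cM^+$ along $\theta_l=\theta\varphi^{-j}\Phi^l:B^+\to C$. Then $E^{(0)}$ is the restriction of $E$ to an open subset of $X_j$. For $l\le l'$, the Frobenius structure identifies $E^{(l)}$ with a Frobenius pull-back of $E^{(l')}$.

For $z\in B^+$ we have $\theta_l(z-\bar{z})\to0$. Indeed, this is clear on $W(\oo_{C^{\flat}})$, and the $\theta_l$ are uniformly bounded. So the differences between the connection matrices of $E^{(l)}$ and of $M_0\otimes_{\theta_l}C$ tend to zero on the fixed affinoid $\cV$. At the Gauss point, $b(E^{(l)})$ is nondecreasing in $l$ by (D2), and tends to $0$ by (D1). Hence it is always zero.

\emph{Step 3: semistable reduction.} Lift $x^+$ to $X_j$. Through $\theta_0$, it gives a valuation of $k(T)$ centred on $\mathbb{A}^d_k$. Apply Kedlaya's theorem to $M_0$, and extend the valuation to $Y'$. Near its centre, choose finite \'etale coordinates $T'$ which map the boundary into the coordinate hyperplanes. Lift the alteration to a map $g$ from a formal lift $\cY'$ to the formal affine space.

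For small $\delta'$, the standard domain $Z'_{\delta'}$ maps into $\cV$. On it, $g^*M_0$ agrees with a logarithmic connection whose Taylor series converges for $|\lambda-1|<1$. After push-forward by $T'$, it has $b=0$ on $[0,\delta']^d$.

Let $b^{(l)}$ be the corresponding function for $g^*E^{(l)}$. We have $b^{(l)}(0)=0$. By (D1), $b^{(l)}$ tends to $0$ at the vertices of $[0,\delta']^d$. By (D3), it is convex and nonnegative, and its slopes have denominators bounded independently of $l$. For large $l$, its initial slope along each edge through $0$ must therefore vanish. By convexity, $b^{(l)}=0$ near $0$. Fix such an $l$. After shrinking $\delta'$, the connection $g^*E^{(l)}$ is trivial on discs.

Let $\Phi'$ be a lift of the $q$-Frobenius to $\cY'$. The maps $\Phi^l\circ g$ and $g\circ\Phi'^l$ agree modulo $p$. On a smaller standard domain, the Taylor series of $E^{(l)}$ therefore gives an isomorphism
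\[
g^*E^{(0)}\cong g^*\Phi^{l*}E^{(l)}\cong\Phi'^{l*}g^*E^{(l)}.
\]
Hence $g^*E^{(0)}$ is trivial on discs. This domain contains a point over $x^+$. The map $g$ is \'etale there, because the point is Zariski generic and we are in characteristic zero.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

\begin{prop}\label{prop:main}
Every point $x^+\in X$ has an \'etale neighbourhood on which $E$ is trivial on discs.
\end{prop}
\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being trivial. By Proposition~\ref{prop:div}, we may assume that $x$ is not divisorial. Choose $X\to S$ as described after Lemma~\ref{lem:product}, and apply Proposition~\ref{prop:curve} to the geometric fibre at $s$. By Krasner's lemma, the covering it requires is dominated by one coming from a finite extension of $\cH(x)$.

By Lemma~\ref{lem:product}, we may thus assume that $X=S\times\Delta$ with $S$ affinoid. Let $z$ be the coordinate on $\Delta$. Let $\Delta'$ be a slightly smaller disc or annulus, with $\tilde{x}$ still in its interior.

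\emph{Case 1: $x$ is not Abhyankar.} Then $\Delta$ is a disc and $E$ is trivial on its geometric fibre. The operator norm of a fixed power of $\partial/\partial z$ is upper semicontinuous on the Berkovich space of $S$. Taking a large power, we find a neighbourhood $S'$ of $s^+$ over which the Taylor series in $z$ converges on $\Delta'$. So $E|_{S'\times\Delta'}$ is the pull-back of its restriction to $z=0$. This restriction belongs to a de Rham bundle on $S'$, and we conclude by induction.

\emph{Case 2: $x$ is Abhyankar.} Then $s$ is Abhyankar, $\Delta$ is an annulus, and $\nabla_z=z\,\partial/\partial z$ is unipotent on the geometric fibre. We spread out this property by the method of \cite[\S3]{K2} and \cite{Sh}. Put
\[
P_l(y)=\prod_{j=1}^l(1-y^2/j^2)=\pm\binom{y-1}{l}\binom{y+l}{l},\qquad Q_l=1-(1-P_l^n)^n.
\]
The polynomial $Q_l$ is integer-valued, of degree $O(l)$. It is congruent to $1$ modulo $y^n$, and to $0$ modulo $(y-j)^n$ for $0<|j|\le l$.

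Let $m$ be a section of $E$. On the geometric fibre write $m=\sum m_jz^j$, where $\nabla_z$ is nilpotent on the $m_j$. The first $n$ derivatives of $Q_l$ at the integers have norm bounded polynomially in $l$. Hence $Q_l(\nabla_z)m$ tends to $m_0$ exponentially fast on the fibre of $\Delta'$. On $S\times\Delta'$ this sequence grows at most exponentially. By Lemma~\ref{lem:two}, it converges on $S'\times\Delta'$ for an \'etale neighbourhood $S'$ of $s^+$.

Choose $n$ sections $m$ whose terms $m_0$ are independent. After shrinking $S'$, the limits form a basis. The matrix of $\nabla_z$ in this basis is nilpotent and independent of $z$ over $s$. Since $s$ is Zariski generic, the same holds over a connected $S'$.

By integrability, the $\oo(S')$-span $E_0=\ker\nabla_z^n$ of this basis is a connection on $S'$, and $\nabla_z$ is a horizontal nilpotent endomorphism of it. Thus $E$ is an iterated extension of pull-backs of subquotients of $E_0$. Moreover, $E_0$ is the restriction of $E$ to a section on which $z$ is constant. We conclude by induction.
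\end{proof}

\begin{proof}[Proof of Main Theorem]
By Proposition~\ref{prop:main} and quasi-compactness, we may assume that $E$ is trivial on discs.

Every smooth quasi-compact rigid space over $C$ has an \'etale covering by generic fibres of polystable formal schemes \cite[Theorem 7.1]{Zav}. So we may assume that $X$ has an affine model which is \'etale over a product of a smooth formal scheme and of formal schemes $t_0\cdots t_l=\varpi$. The functions $t_i$ are units on $X$. Let $X'\to X$ be obtained by adjoining all their $m_0$-th roots.

Over any $C'$, a formal fibre of $X$ is a space $\bA(Q)\times\D^e$ whose annular coordinates are among the $t_i$. By Proposition~\ref{prop:fuchs}, $E$ is unipotent on its Kummer covering of exponent $m_0$.

Now consider a morphism $\bA(Q')\times\D^{e'}\to X'_{C'}$. A power-bounded function on the source has constant reduction, as its Laurent expansion shows. Hence the composite to $X_{C'}$ lands in one formal fibre, and it factors through the Kummer covering of that fibre. So the pull-back of $E$ is unipotent. By Proposition~\ref{prop:fuchs}, the pull-back of $\cE$ has the form $\cE(\cF,N)$.

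Thus $\cE|_{X'}$ is semi-stable. This property is stable under pull-back, so a second application of \cite{Zav} completes the proof.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Constructibility of Newton strata}
Let $\mathfrak{X}$ be an affine polystable model as above, and $Z$ an irreducible subvariety of its special fibre. After shrinking $Z$, it is smooth and affine, and each $t_i$ is zero or invertible on it. Let $\mathfrak{Z}$ be a smooth formal lift of $Z$. The inclusion lifts to a map $\mathfrak{Z}\to\mathfrak{X}$. To construct it, lift the invertible $t_i$, take suitable constants times units for the others, and use \'etaleness. We call $\mathfrak{Z}$ a \emph{slice}.

\begin{thm}\label{thm:newton}
Let $X$ be smooth and quasi-compact over $C$, and $\cE$ a de Rham bundle. There is a finite partition of $X$ into constructible subsets such that the Newton polygon of $\cE$ is constant on the rank one points of each.
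\end{thm}
\begin{proof}
Take $X'=\mathfrak{X}_C$ as in Main Theorem. Over any $C'$, the polygon is constant on each formal fibre. By Corollary~\ref{cor:generic}, after shrinking $Z$ it is constant on the generic fibre of a slice. It is then constant on all rank one points specializing into $Z$. Noetherian induction gives the partition for $X'$. We group its members by polygon.

The images of these members cover $X$ and are compact in the constructible topology. They are disjoint, since every nonempty constructible subset of $X'\times_XX'$ contains a classical point. Hence they are constructible.
\end{proof}

\subsection{De Rham local systems}
Finally, we show that Main Theorem contains the arithmetic theorem.

\begin{thm}[{Du \cite[Theorem 1.4]{Du}}]
Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field. Let $\mathbb{L}$ be a de Rham local system on a smooth quasi-compact rigid space $X$ over $K$. On some quasi-compact \'etale covering of $X$, the stalks of $\mathbb{L}$ at all classical points are semi-stable.
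\end{thm}
\begin{proof}
Let $C$ be the completed algebraic closure of $K$, and $\cE$ the bundle attached to $\mathbb{L}$. At a classical point $x$, it is the equivariant bundle attached to $D_{\mathrm{pst}}(\mathbb{L}_x)$ \cite[Chapitre 10]{FF}. So inertia acts on $V_x$ through a finite group, and it acts trivially if and only if $\mathbb{L}_x$ is semi-stable.

The covering given by Main Theorem descends to a finite extension of $K$. By \cite{Har}, we may therefore assume that $X$ has a strictly semistable model and that $\cE$ is semi-stable on $X_C$. By Noetherian induction, it suffices to find, for each irreducible $Z$ in the special fibre, a finite extension of $K$ which works over a dense open subset of $Z$.

After enlarging $K$ and shrinking $Z$, there is a slice $\mathfrak{Z}$ over $\oo_K$ on which the Newton polygon is constant. On its generic fibre the $V_x$ form a local system \cite[Theorem II.2.19]{FS}. At its Shilov point, the geometric inertia group acts trivially by Theorem~\ref{thm:sen}. This group is the intersection of the inertia groups over the finite extensions of $K$. So, after enlarging $K$ again, $\Lambda/p^2$ is unramified at that point. After shrinking $Z$, it extends to a finite \'etale covering of $\mathfrak{Z}$.

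Every closed point of $Z$ lifts to a point $x_0$ of $\mathfrak{Z}$ over an unramified extension of $K$. Inertia acts on $V_{x_0}$ through a finite subgroup of $1+p^2\mathrm{End}(\Lambda)$, hence trivially. By semi-stability, $V$ is constant on the geometric formal fibre of $x_0$ in $X$. So inertia acts trivially on $V_x$ for every classical point $x$ of that fibre.
\end{proof}

\end{document}
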